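\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\title{The order of the Ramsey number $R(3,\ldots,3,t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pr}[1]{\mbox{Pr}\left(#1\right)}
\newcommand{\ev}[1]{\mathbb{E}\left(#1\right)}
\newcommand{\lp}{\left(}
\newcommand{\rp}{\right)}
\newcommand{\ca}[1]{\mathcal{#1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}

\begin{document}

\maketitle

\begin{abstract}
We ask how small the independence number of a union of $k$ triangle-free graphs can be. For every fixed $k$, we prove that the Ramsey number $R(3,\ldots,3,t)$, with $k$ entries equal to $3$, is $\Theta(t^{k+1}/(\log t)^k)$. The case $k=1$ is Kim's theorem. For $k \ge 2$ this closes the gap of $(\log t)^k$ left by Alon and R\"odl and by He and Wigderson. The main step is to find a triangle-free graph in which $t$ random vertices span no edge with probability at most $(C\log t/t)^t$, which is best possible apart from the value of $C$.
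\end{abstract}

\section{Introduction}\label{sec:intro}

For fixed graphs $H_1,\ldots,H_k$, the Ramsey number $R(H_1,\ldots,H_k,K_t)$ is the least $n$ with the following property: whenever $G_1,\ldots,G_k$ are graphs on the same $n$ vertices and each $G_i$ is $H_i$-free, their union has an independent set of size $t$. When every $H_i$ is a triangle we denote this number by $R_k(t)$. Thus $R_1(t)=R(3,t)$ and $R_2(t)=R(3,3,t)$.

Finding the order of magnitude of such numbers has been a principal reason to study the $H$-free process of Erd\H{o}s, Suen and Winkler \cite{ESW}, which adds random edges one at a time while avoiding a copy of $H$. For triangles the process succeeds. Ajtai, Koml\'os and Szemer\'edi \cite{AKS} showed that $R(3,t)=O(t^2/\log t)$, Kim \cite{K} gave a matching lower bound, and Bohman \cite{B} showed that the triangle-free process also attains it. Bohman and Keevash \cite{BK} then used the process to obtain lower bounds for larger cliques and for cycles. Picollelli \cite{P} found the order of both the final size and the independence number of the $C_4$-free process, thereby showing that its final graph gives nothing more for $R(C_4,K_t)$. The order of the final maximum degree is now known for every strictly $2$-balanced $H$ \cite{MD}.

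For larger cliques, the greedy bounds have been overtaken by algebraic constructions of Mattheus and Verstra\"ete \cite{MV} and Brada\v{c} \cite{Br}, and even the power of the logarithm in $R(4,t)$ has been identified \cite{LZ}. Nevertheless, to our knowledge $R(3,t)$ has remained the only number $R(s_1,\ldots,s_k,t)$, with the $s_i \ge 3$ fixed, that is known to within a constant factor.

The numbers $R_k(t)$ are the natural next case. Erd\H{o}s and S\'os conjectured that $R(3,3,t)/R(3,t)$ tends to infinity, and Alon and R\"odl \cite{AR} proved this by determining $R_k(t)$ up to a power of $\log t$. The best bounds we know of for fixed $k \ge 2$ are
\[ \Omega\lp \frac{t^{k+1}}{(\log t)^{2k}} \rp \le R_k(t) \le O\lp \frac{t^{k+1}}{(\log t)^{k}} \rp. \]
The lower bound is a refinement of the one in \cite{AR} due to He and Wigderson \cite{HW}. The upper bound is from \cite{AR}, together with an observation of Sudakov that removes a power of $\log\log t$. We show that the upper bound is the truth.

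\begin{theorem}\label{thm:ramsey}
There is an absolute constant $C$ such that, for all sufficiently large $t$ and all $k \ge 1$,
\[ R_k(t) > \frac{t}{e}\lp \frac{t}{C\log t} \rp^k. \]
Hence $R_k(t)=\Theta(t^{k+1}/(\log t)^k)$ for every fixed $k$.
\end{theorem}

\noindent In particular, the ratio considered by Erd\H{o}s and S\'os is $\Theta(t/\log t)$. The same order of magnitude holds for a wider class of forbidden graphs, which includes the diamond and all books and fans.

\begin{corollary}\label{cor:general}
Suppose each of the fixed graphs $H_1,\ldots,H_k$ contains a triangle and can be made a forest by deleting one vertex. Then
\[ R(H_1,\ldots,H_k,K_t)=\Theta\lp \frac{t^{k+1}}{(\log t)^k} \rp. \]
\end{corollary}

We deduce Theorem \ref{thm:ramsey} from a result about a single graph. Let $\pi_t(G)$ be the probability that $t$ vertices of $G$, chosen independently and uniformly at random, span no edge. Let $\pi(t)$ be the infimum of $\pi_t(G)$ over all triangle-free $G$. By taking blow-ups, one sees that $\pi(t)$ is also the limiting minimum density of independent $t$-sets in large triangle-free graphs. The problem of determining this density goes back to Erd\H{o}s \cite{E}. Nikiforov \cite{N} disproved Erd\H{o}s's proposed answer, and exact values are known for small $t$ \cite{DHMNS,PV}. We determine $\pi(t)^{1/t}$ to within a constant factor.

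\begin{theorem}\label{thm:density}
There are constants $c,C>0$ such that, for all sufficiently large $t$,
\[ \lp \frac{c\log t}{t} \rp^t \le \pi(t) \le \lp \frac{C\log t}{t} \rp^t. \]
\end{theorem}

\noindent The counting argument of \cite{AR} corresponds to an upper bound with $(\log t)^2$ in place of $\log t$. We make no attempt to optimize constants. Our graphs contain large complete bipartite subgraphs, so the method does not improve the bounds on $R(C_4,K_t)$.

Two ingredients of the proof are due to others. The passage from one graph to $k$ colors by random superposition is that of Alon and R\"odl. The graph we use is the product of two random graphs introduced by Hefty, Horn, King and Pfender \cite{HHKP}, following work of Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS}, to improve the constant in $R(3,t)$. It is also used for odd cycles in \cite{CJMPS}. Those papers bound the independence number of a sparse random part of the product. Our contribution is a sharp estimate of $\pi_t$ for the whole product.

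The estimate rests on the following observation. The vertices of the product are pairs from $[s^2]$, where $s$ is of order $t/\log t$. There are only $e^{O(t)}$ subsets of $[s^2]$ of size $s$, so we can afford a union bound over all of them, and a random coordinate lies in a given one with probability $1/s$. This is exactly the cost per vertex that we need. We show that, apart from some very unlikely samples, each sampled vertex either has a coordinate in one of two such sets or must avoid $\Omega(t)$ potential edges.

In Section \ref{sec:product} we define the graph, state our main estimate (Lemma \ref{lem:main}), and derive the results above from it. Section \ref{sec:prelim} collects the facts we need about the binomial random graph, and Section \ref{sec:main} contains the proof of Lemma \ref{lem:main}.

\section{The product graph}\label{sec:product}

\subsection{Definitions and notation}\label{sec:def}

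Logarithms are natural, $t$ is assumed to be sufficiently large, and an event holds \textbf{with high probability} if its probability tends to $1$ as $t \to \infty$. We set
\begin{equation}\label{eq:params}
K=10^5, \qquad s=\left\lfloor \frac{t}{K\log t} \right\rfloor, \qquad N=s^2, \qquad p=\frac{1}{256s},
\end{equation}
and
\begin{equation}\label{eq:params2}
m=\lfloor t/8 \rfloor, \qquad \ell=\lceil mN^{-1/8} \rceil, \qquad r=\lceil N^{1/20} \rceil.
\end{equation}

Let $\Gamma$ be a graph on $[N]$. Adapting a term from \cite{P}, we say that $u$ is \textbf{covered with} $v$ in $\Gamma$, or that the pair $uv$ is \textbf{covered}, if $u$ and $v$ have a common neighbor. Here we allow $u=v$.

Fix a linear order on the $2$-element subsets of $[N]$. Let $\Gamma^\circ$ be obtained from $\Gamma$ by simultaneously deleting the last edge of every triangle of $\Gamma$. Then $\Gamma^\circ$ is triangle-free.

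Given graphs $A$ and $B$ on $[N]$, we define a graph $G(A,B)$ on $[N]\times[N]$ by joining $(a,b)$ to $(a',b')$ if at least one of the following holds:
\begin{itemize}
\item[1.] $aa'$ is an edge of $A^\circ$, and $b$ is not covered with $b'$ in $B$;
\item[2.] $bb'$ is an edge of $B^\circ$, and $a$ is not covered with $a'$ in $A$.
\end{itemize}

\begin{claim}\label{clm:trianglefree}
$G(A,B)$ is triangle-free.
\end{claim}

\begin{proof}
Suppose $(a,b)$, $(a',b')$ and $(a'',b'')$ form a triangle. Two of its edges satisfy the same rule, so by symmetry we may assume that both edges at $(a,b)$ satisfy rule 1. Then $a$ is a common neighbor of $a'$ and $a''$ in $A$, so the third edge cannot satisfy rule 2. It therefore satisfies rule 1, and $a,a',a''$ form a triangle in $A^\circ$, a contradiction.
\end{proof}

A sequence $y_1,\ldots,y_m$ in $[N]$ is \textbf{spread} if no value occurs in it more than $\ell$ times. A vertex $u$ is \textbf{exceptional} for this sequence in $\Gamma$ if $u$ is covered with $y_j$ for more than $m/4$ indices $j$. We call $\Gamma$ \textbf{good} if every spread sequence has at most $s$ exceptional vertices.

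\subsection{The lower bound on $R_k(t)$}\label{sec:lower}

Let $A$ and $B$ be copies of the binomial random graph $G(N,p)$, and let $x_1,\ldots,x_t$ be uniformly random elements of $[N]\times[N]$, all of these being independent. We write $x_i=(a_i,b_i)$ and call $(x_1,\ldots,x_t)$ the \textbf{sample}. Let $\ca{G}$ be the event that both $A$ and $B$ are good, and let $\ca{I}$ be the event that the sample spans no edge of $G(A,B)$. The next two lemmas are proved in Sections \ref{sec:main} and \ref{sec:cover}, respectively.

\begin{lemma}\label{lem:main}
$\pr{\ca{G}\land\ca{I}} \le (7K/s)^t$.
\end{lemma}

\begin{lemma}\label{lem:good}
With high probability, $G(N,p)$ is good.
\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:density}]
By Lemma \ref{lem:good} we have $\pr{\ca{G}}\ge 1/2$, so Lemma \ref{lem:main} gives $\pr{\ca{I}\mid\ca{G}} \le 2(7K/s)^t$. Hence, for some choice of $A$ and $B$, the graph $G=G(A,B)$ satisfies
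\begin{equation}\label{eq:host}
\pi_t(G) \le 2\lp \frac{7K}{s} \rp^t \le \lp \frac{C\log t}{t} \rp^t, \qquad\text{where } C=8K^2.
\end{equation}
This graph is triangle-free by Claim \ref{clm:trianglefree}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:ramsey}]
Let $G$ be a triangle-free graph satisfying \eqref{eq:host}, and put
\[ n=\left\lfloor \frac{t}{e}\lp \frac{t}{C\log t} \rp^k \right\rfloor. \]
Choose maps $\phi_1,\ldots,\phi_k$ from $[n]$ to $V(G)$ independently and uniformly at random. Let $G_i$ be the graph on $[n]$ in which $uv$ is an edge whenever $\phi_i(u)\phi_i(v)$ is an edge of $G$. Each $G_i$ is triangle-free.

A given $t$-set is independent in all of $G_1,\ldots,G_k$ with probability $\pi_t(G)^k$. The expected number of independent $t$-sets in the union is therefore
\[ \binom{n}{t}\pi_t(G)^k < \lp \frac{en}{t} \rp^t \lp \frac{C\log t}{t} \rp^{kt} \le 1. \]
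So for some choice of the maps there is no such set, and $R_k(t)\ge n+1$.
\end{proof}

\subsection{The upper bound on $R_k(t)$}\label{sec:upper}

The upper bound in Theorem \ref{thm:ramsey} is known. We include a proof in the generality needed for Corollary \ref{cor:general}, using the following standard estimate for graphs with few triangles.

\begin{lemma}[\cite{Bo}, Lemma 12.16]\label{lem:fewtriangles}
If an $n$-vertex graph $G$ has average degree at most $d$ and at most $h$ triangles, where $h \ge n$, then
\[ \alpha(G) \ge \frac{n}{10d}\lp \log d-\frac12\log\frac{h}{n} \rp. \]
\end{lemma}

\begin{proof}[Proof of Corollary \ref{cor:general} and of the upper bound in Theorem \ref{thm:ramsey}]
A triangle-free graph is $H_i$-free, so the lower bound in the corollary follows from Section \ref{sec:lower}.

For the upper bound, let $v$ be the largest order of any $H_i$, and put $\theta=t/\log t$. We show by induction on $k$ that the Ramsey number is at most $C_kt\theta^k$, where $C_k$ depends only on $k$ and $v$. For $k=0$ we may take $C_0=1$. Now let $k \ge 1$, and let $G_1,\ldots,G_k$ be edge-disjoint graphs on $[n]$ such that $G_i$ is $H_i$-free and the union $G$ satisfies $\alpha(G)<t$.

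Write $N_i(x)$ for the neighborhood of $x$ in $G_i$. The subgraph of $G_i$ induced on $N_i(x)$ avoids a fixed forest on fewer than $v$ vertices, so it has no subgraph of minimum degree at least $v$. It is therefore $v$-colorable and has at most $v|N_i(x)|$ edges. Each color class spans no edge of $G_i$, so we may apply the induction hypothesis to it. This gives
\[ \Delta(G) \le d, \qquad\text{where } d=kvC_{k-1}t\theta^{k-1}. \]
In the same way, for $i \ne j$ the set $N_i(x)\cap N_j(y)$ splits into at most $v^2$ classes, each spanning no edge of $G_i\cup G_j$. Hence
\[ |N_i(x)\cap N_j(y)| \le v^2C_{k-2}t\theta^{k-2}. \]

At most $vnd$ triangles of $G$ lie in a single $G_i$. Every other triangle consists of an edge $xy$ of $G$ and a vertex of $N_i(x)\cap N_j(y)$ for some $i\ne j$. As $d/\theta \ge t\theta^{k-2}\ge 1$, the total number of triangles is at most $C'nd^2/\theta$, where $C' \ge 1$ depends only on $k$ and $v$. By Lemma \ref{lem:fewtriangles},
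\[ t>\alpha(G)\ge\frac{n}{20d}\log\frac{\theta}{C'}\ge\frac{n\log t}{30d}. \]
Thus $n<30d\theta$, which completes the induction.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:density}]
Let $G$ be triangle-free and let $n=R_1(t)=O(t^2/\log t)$. Among any $n$ vertices of $G$, repetitions allowed, some $t$ span no edge. Choosing the $n$ vertices at random and taking expectations gives $\binom{n}{t}\pi_t(G)\ge 1$. Hence $\pi_t(G)\ge (t/(en))^t\ge(c\log t/t)^t$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Inequalities for the parameters}\label{sec:ineq}

By \eqref{eq:params}, we have
\[ t=N^{1/2+o(1)}, \qquad t/s=(1+o(1))K\log t, \qquad (2-o(1))\log t\le\log N\le 2\log t. \]
In particular, $pm/5=(1+o(1))K\log t/10240$. For large $t$ it follows that
\begin{equation}\label{eq:ineq}
\frac{pm}{5}\ge 3\log N, \qquad \frac{t}{Ks}\le\log N, \qquad N^{2s}\le e^{4t/K}.
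\end{equation}
By \eqref{eq:params2}, we also have
\begin{equation}\label{eq:ineq2}
\frac{m}{\ell}\le N^{1/8}, \qquad \frac{r^2\ell}{m}=o(1).
\end{equation}

\subsection{Covered pairs}\label{sec:cover}

We first prove a version of Lemma \ref{lem:good} for small sets. In this subsection $\Gamma=G(N,p)$, and $\Gamma(Y)$ denotes the set of vertices having a neighbor in $Y$.

\begin{claim}\label{clm:smallsets}
With high probability, for every set $Y$ of $r$ vertices, at most $s$ vertices are covered in $\Gamma$ with more than $r/8$ members of $Y$.
\end{claim}

\begin{proof}
We begin by showing that the following hold with high probability:
\begin{itemize}
\item[(a)] every vertex has degree at most $s/128$;
\item[(b)] any two distinct vertices have at most $\log N$ common neighbors;
\item[(c)] for every $r$-set $Y$, fewer than $s/4$ vertices outside $Y$ have more than $r/16$ neighbors in $\Gamma(Y)\setminus Y$.
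\end{itemize}
A binomial variable with mean $\mu$ is at least $z$ with probability at most $(e\mu/z)^z$. As $Np^2<1$, this gives (b). Since $s/128=2Np$, Chernoff's inequality gives (a).

For (c), fix disjoint sets $X$ and $Y$ with $|X|=\lceil s/4\rceil$ and $|Y|=r$, and reveal all pairs that meet $Y$. In view of (a), we need only consider outcomes with $|\Gamma(Y)|\le rs/128$. The pairs with one end in $X$ and the other in $\Gamma(Y)\setminus Y$ have not been revealed. The number of edges among them is therefore binomial, with mean at most $|X|rsp/128=2^{-15}r|X|$.

If every vertex of $X$ has more than $r/16$ neighbors in $\Gamma(Y)\setminus Y$, then there are at least $r|X|/32$ such edges, since each edge is counted at most twice. This has probability at most $2^{-r|X|/32}$. There are at most $N^{r+|X|}$ choices of $X$ and $Y$, and both $r$ and $|X|$ are much larger than $\log N$, so (c) follows from a union bound.

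Now assume (a), (b) and (c), and fix an $r$-set $Y$. Let $w(v)$ be the number of neighbors of $v$ in $Y$, and let
\[ Z=Y\cup\{v:w(v)\ge2\}. \]
By (b), $|Z|\le r^2\log N$. Using (b) again, the number of vertices with two or more neighbors in $Z$ is at most $|Z|^2\log N=N^{1/5+o(1)}=o(s)$.

Call $v$ heavy if $w(v)>r/32$. If there were $64$ heavy vertices, then by (b) they would together have at least $2r-\binom{64}{2}\log N>r$ neighbors in $Y$, which is impossible. So, by (a), at most $s/2$ vertices have a heavy neighbor.

We discard the vertices of $Y$, those with two or more neighbors in $Z$, those with a heavy neighbor, and those counted in (c). At most $r+o(s)+s/2+s/4\le s$ vertices are discarded.

Let $u$ be any other vertex. The number of members of $Y$ covered with $u$ is at most the sum of $w(v)$ over the neighbors $v$ of $u$. At most one of these neighbors lies in $Z$, and it contributes at most $r/32$. Every other neighbor contributes at most $1$, and contributes $0$ unless it lies in $\Gamma(Y)\setminus Y$. The sum is thus at most $r/32+r/16<r/8$.
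\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:good}]
Suppose $\Gamma$ satisfies the conclusion of Claim \ref{clm:smallsets}, and let $y_1,\ldots,y_m$ be spread. Choose $r$ indices from $[m]$ independently and uniformly at random. By \eqref{eq:ineq2}, the probability that two of the corresponding terms are equal is at most $r^2\ell/m=o(1)$.

If $u$ is exceptional, then each chosen term is covered with $u$ with probability more than $1/4$. By Hoeffding's inequality, the probability that at most $r/8$ of them are covered with $u$ is at most $e^{-r/32}=o(1/N)$. Hence there is a set $Y$ of $r$ distinct vertices such that every exceptional vertex is covered with more than $r/8$ members of $Y$. By the claim, there are at most $s$ exceptional vertices.
\end{proof}

\subsection{Avoiding a set of pairs}\label{sec:avoid}

The edges of $\Gamma^\circ$ are not independent, but for uncovered pairs the following substitute is enough.

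\begin{lemma}\label{lem:avoid}
Let $\Gamma=G(N,p)$, let $F$ be a fixed set of $2$-element subsets of $[N]$, and let $f\ge0$. With probability at least $1-e^{-pf}$, either $F$ contains an edge of $\Gamma^\circ$, or fewer than $f$ pairs of $F$ are uncovered in $\Gamma$.
\end{lemma}

\begin{proof}
Reveal the pairs of $[N]$ in the order fixed in Section \ref{sec:def}. Call a pair of $F$ a trial if, when we reach it, it is not covered by the edges revealed so far. Conditioned on the past, each trial is an edge of $\Gamma$ with probability $p$, and in that case it is an edge of $\Gamma^\circ$.

Every pair of $F$ that is uncovered in $\Gamma$ is a trial. So if both alternatives fail, then there are at least $\lceil f\rceil$ trials and the first $\lceil f\rceil$ of them are all non-edges. This has probability at most $(1-p)^{f}\le e^{-pf}$.
\end{proof}

\section{Proof of Lemma \ref{lem:main}}\label{sec:main}

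We call a set $J\subseteq[t]$ of size $m$ an \textbf{$a$-frame} if the values $a_j$, $j\in J$, are distinct and the sequence $(b_j)_{j\in J}$ is spread. We define a \textbf{$b$-frame} by exchanging the two coordinates. Let $\ca{F}_a$ and $\ca{F}_b$ be the events that the sample has an $a$-frame and a $b$-frame, respectively.

\subsection{Samples without a frame}\label{sec:noframe}

\begin{claim}\label{clm:noframe}
$\pr{\overline{\ca{F}_a}\land\overline{\ca{F}_b}}\le s^{-t}$.
\end{claim}

\begin{proof}
Suppose there is no frame of either kind. Take a maximal set $J\subseteq[t]$ on which the $a_j$ are distinct and no value of $b_j$ occurs more than $\ell$ times. As there is no $a$-frame, $|J|<m$.

Let $X_1=\{a_j:j\in J\}$, and let $Y_1$ be the set of values taken by $b_j$ for exactly $\ell$ indices $j\in J$. Then $|X_1|\le m$, and $|Y_1|\le N^{1/8}$ by \eqref{eq:ineq2}. By the maximality of $J$, every $i\in[t]$ has $a_i\in X_1$ or $b_i\in Y_1$.

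Exchanging the coordinates gives sets $X_2$ and $Y_2$, with $|X_2|\le N^{1/8}$ and $|Y_2|\le m$, such that every $i$ has $a_i\in X_2$ or $b_i\in Y_2$. It follows that the whole sample lies in
\[ (X_1\times Y_2)\ \cup\ (X_2\times[N])\ \cup\ ([N]\times Y_1). \]
The density of this set in $[N]\times[N]$ is at most $m^2/N^2+2N^{-7/8}\le 3N^{-7/8}$. The number of choices for the four sets is at most $(N+1)^{2m+2N^{1/8}}=N^{t/4+o(t)}$. The probability in question is therefore at most
\[ N^{t/4+o(t)}\lp 3N^{-7/8}\rp^t=N^{-5t/8+o(t)}\le N^{-t/2}=s^{-t}. \qedhere \]
\end{proof}

\subsection{Samples with a frame}\label{sec:frame}

A \textbf{pattern} $P$ consists of an $m$-set $J\subseteq[t]$, a partition $[t]=I_1\cup I_2\cup I_3$ whose parts may be empty, and two sets $X,Y\subseteq[N]$ of size $s$. By \eqref{eq:ineq}, the number of patterns is at most
\begin{equation}\label{eq:patterns}
2^t\cdot 3^t\cdot N^{2s}\le \lp 6e^{4/K} \rp^t.
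\end{equation}

Given a pattern $P$, let $U$ be the number of distinct values among the $a_i$ with $i\in I_3$, and let
\[ F=\big\{ \{a_i,a_j\} : i\in I_3,\ j\in J,\ a_i\ne a_j,\ b_i \text{ is not covered with } b_j \text{ in } B \big\}. \]
Both $U$ and $F$ are determined by $P$, the sample and $B$; neither depends on $A$. Let $\ca{E}_P$ be the event that
\begin{itemize}
\item[(i)] $a_i\in X$ for all $i\in I_1$, and $b_i\in Y$ for all $i\in I_2$; and
\item[(ii)] $F$ contains no edge of $A^\circ$, and at least $Um/5$ pairs of $F$ are uncovered in $A$.
\end{itemize}

\begin{claim}\label{clm:pattern}
If $\ca{G}\land\ca{I}\land\ca{F}_a$ holds, then $\ca{E}_P$ holds for some pattern $P$.
\end{claim}

\begin{proof}
Let $J$ be an $a$-frame. Both $(a_j)_{j\in J}$ and $(b_j)_{j\in J}$ are spread. As $A$ and $B$ are good, we may choose an $s$-set $X$ containing every vertex exceptional for $(a_j)_{j\in J}$ in $A$, and an $s$-set $Y$ containing every vertex exceptional for $(b_j)_{j\in J}$ in $B$. Put
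\[ I_1=\{i:a_i\in X\}, \qquad I_2=\{i\notin I_1:b_i\in Y\}, \qquad I_3=[t]\setminus(I_1\cup I_2). \]
Then (i) holds. If $F$ contained an edge of $A^\circ$, rule 1 would give an edge of $G(A,B)$ inside the sample, contrary to $\ca{I}$.

It remains to count the uncovered pairs. Fix $i\in I_3$. Since $a_i\notin X$, at most $m/4$ indices $j\in J$ have $a_j$ covered with $a_i$ in $A$. Since $b_i\notin Y$, at most $m/4$ have $b_j$ covered with $b_i$ in $B$. At most one has $a_j=a_i$. The remaining indices give at least $m/2-1$ pairs of $F$ that contain $a_i$ and are uncovered in $A$, and these pairs are distinct because the $a_j$ are.

We sum over the $U$ distinct values of $a_i$, counting each pair at most twice. This gives at least $U(m/2-1)/2\ge Um/5$ uncovered pairs, so (ii) holds.
\end{proof}

\begin{claim}\label{clm:probability}
For every pattern $P$, $\pr{\ca{E}_P}\le(K/s)^t$.
\end{claim}

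\begin{proof}
Condition on the sample and on $B$. This fixes $F$ and $U$, and determines whether (i) holds. By Lemma \ref{lem:avoid} and \eqref{eq:ineq}, the conditional probability of (ii) is at most $e^{-pUm/5}\le N^{-3U}$.

The event (i) has probability $s^{-|I_1|-|I_2|}$. It depends only on the $x_i$ with $i\notin I_3$, while $U$ depends only on those with $i\in I_3$. Hence
\begin{equation}\label{eq:split}
\pr{\ca{E}_P}\le s^{-|I_1|-|I_2|}\cdot\ev{N^{-3U}}.
\end{equation}

Let $n_3=|I_3|$. It suffices to show that $\ev{N^{-3U}}\le(K/s)^{n_3}$. This is trivial if $n_3=0$, so suppose $n_3\ge1$. For $u\ge1$, a union bound over the possible sets of values gives
\[ \pr{U=u}\le N^u\lp \frac{u}{N} \rp^{n_3}. \]
Using $N=s^2$, the inequality $z\le e^z$, and \eqref{eq:ineq}, we have
\[ \lp \frac{u}{N} \rp^{n_3}=\lp \frac{K}{s} \rp^{n_3}\lp \frac{u}{Ks} \rp^{n_3}\le\lp \frac{K}{s} \rp^{n_3}\exp\lp \frac{ut}{Ks} \rp\le\lp \frac{K}{s} \rp^{n_3}N^u. \]
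Consequently
\[ \ev{N^{-3U}}\le\lp \frac{K}{s} \rp^{n_3}\sum_{u\ge1}N^{-u}\le\lp \frac{K}{s} \rp^{n_3}, \]
and the claim follows from \eqref{eq:split}.
\end{proof}

\subsection{Combining the estimates}\label{sec:combine}

By Claims \ref{clm:pattern} and \ref{clm:probability} and the count \eqref{eq:patterns},
\[ \pr{\ca{G}\land\ca{I}\land\ca{F}_a}\le\lp \frac{6e^{4/K}K}{s} \rp^t. \]
The construction is symmetric in its two coordinates, so the same bound holds with $\ca{F}_b$ in place of $\ca{F}_a$. Adding the bound of Claim \ref{clm:noframe}, we obtain
\[ \pr{\ca{G}\land\ca{I}}\le 2\lp \frac{6e^{4/K}K}{s} \rp^t+s^{-t}\le\lp \frac{7K}{s} \rp^t \]
for large $t$. This proves Lemma \ref{lem:main}. \qed

\end{document}
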